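\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[centering]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\VWA}{VWA}
\DeclareMathOperator{\inj}{inj}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
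\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bp}{\mathbf p}
\newcommand{\ve}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}

\begin{document}
\title{An inhomogeneous Jarn\'ik theorem for self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^d$ be a self-similar set of dimension $\delta$ which satisfies the open set condition and lies in no hyperplane. For every shift $\theta\in\R^d$, every non-increasing $\psi$ and every dimension function close to $r^\delta$, we prove a zero--full law for the Hausdorff measure of the set of $x\in K$ such that $\|qx-\theta\|<\psi(q)$ infinitely often. For $\psi(q)=q^{-\tau}$, this set has dimension $\delta+\frac{d+1}{1+\tau}-d$ on an interval $1/d\le\tau<\alpha$ that does not depend on $\theta$. For these sets, which include the middle-third Cantor set, this removes the local counting hypothesis from a theorem of He and Liao and closes the gap between their two bounds.

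The shift may also be a H\"older function of $x$ of any exponent greater than $1/(d+1)$, and the law fails at the exponent $1/(d+1)$. The proof rests on an effective unipotent invariance theorem for self-similar measures in the space of affine lattices, with a rate that is uniform in the shift.
\end{abstract}
\maketitle

\section{Introduction}
Fix $d\ge1$, and write $\|x\|$ for the distance from $x\in\R^d$ to $\Z^d$ in the supremum norm. Given a non-increasing function $\psi:\N\to(0,\infty)$ and a map $\theta:\R^d\to\R^d$, put
\[
W_d(\psi,\theta):=\{x\in\R^d:\|qx-\theta(x)\|<\psi(q)\text{ for infinitely many }q\in\N\}.
\]
The classical inhomogeneous problem is that of a constant shift $\theta\in\R^d$. We set $\psi_\tau(q)=q^{-\tau}$ and
\[
\tau(\psi):=\liminf_{q\to\infty}\frac{-\log\psi(q)}{\log q},\qquad \VWA_d(\theta):=\bigcup_{\tau>1/d}W_d(\psi_\tau,\theta).
\]
Let $E_d(\tau,\theta)$ be the set of $x$ with $\sup\{\tau':x\in W_d(\psi_{\tau'},\theta)\}=\tau$. In the ambient space, one series decides the size of $W_d(\psi,\theta)$.

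\medskip
\noindent\textbf{Inhomogeneous Khintchine--Jarn\'ik theorem} (see \cite[Theorem 6.1]{BRV}). \emph{For $\theta\in\R^d$ and $0<s\le d$, the set $[0,1]^d\cap W_d(\psi,\theta)$ has zero or full $\cH^s$-measure according as $\sum_q q^{d-s}\psi(q)^s$ converges or diverges.}
\medskip

A question of Mahler \cite{Mahler} led to the search for such laws on a self-similar set $K$. For self-similar measures and $\theta=0$, Khintchine's theorem was proved by B\'enard, He and Zhang \cite{BHZ1,BHZ2}, following earlier results such as \cite{KLW,KL}. For Hausdorff dimension, with $\delta=\hdim K$, the value expected for $\tau$ near $1/d$ is
\[
s(\tau):=\delta+\frac{d+1}{1+\tau}-d.
\]

\noindent\textbf{Conjecture BD} (Bugeaud and Durand \cite{BD}). \emph{If $K$ is the middle-third Cantor set, then $\hdim(K\cap W_1(\psi_\tau,0))=\max\{s(\tau),\delta/(1+\tau)\}$ for all $\tau>1$.}
\medskip

After work of Yu \cite{Yu} and Chen \cite{Chen} on the line, He and Liao \cite{HL1} gave a general conditional theorem. Its hypothesis concerns the sets
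\[
A_Q(\eta,\theta):=\{x\in\R^d:\|qx-\theta(x)\|<\eta\text{ for some }Q\le q<2Q\}.
\]

\begin{definition}[\cite{HL1}]
A measure $\mu$ has the \emph{$(\alpha,\beta,\theta)$-local counting property} if $\mu(B\cap A_Q(\eta,\theta))\asymp\mu(B)Q\eta^d$ whenever $Q$ is large, $Q^{-\alpha}\le\eta\le Q^{-1/d}$, and $B$ is a ball of diameter at least $Q^{-\beta}$ centred on the support of $\mu$.
\end{definition}

\noindent\textbf{Theorem HL} (\cite[Theorem 1.2]{HL1}). \emph{Suppose that a compact set $K$ carries a $\delta$-Ahlfors regular measure with this property, where $\theta\in\R^d$, $0<\beta<1$ and $1/d<\alpha<\frac{1+\delta-\beta\delta}{d-\delta}$. If $\tau=\tau(\psi)\in(1/d,\alpha)$, then}
\[
\min\Big\{\delta-\frac{(\tau d-1)s(\tau)}{\beta\delta},\ s(\tau)\Big\}\le\hdim\big(K\cap W_d(\psi,\theta)\big)\le s(\tau).
\]

These two bounds differ throughout the stated range. For $\theta=0$ a better lower bound is given in \cite{HL1}. More recently, He and Liao \cite{HL2} proved that $K\cap W_d(\psi_\tau,0)$ has dimension $s(\tau)$ and infinite $\cH^{s(\tau)}$-measure for $\tau$ slightly above $1/d$, for every strongly irreducible self-similar set with the open set condition.

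For other shifts, even the hypothesis of Theorem HL was verified in \cite{HL1} only for missing digits measures on the line of Fourier $l^1$-dimension greater than $1/2$. Chow and Yu \cite{CY} obtained an inhomogeneous Khintchine theorem and the upper bound $s(\tau)$, again for large Fourier $l^1$-dimension. We treat all shifts, with no assumption on the thickness of $K$.

\begin{theorem}\label{t:main}
Let $K\subset\R^d$ be a self-similar set which satisfies the open set condition and lies in no affine hyperplane. Let $\delta=\hdim K$ and $\frac1{d+1}<\gamma\le1$. There is $\ve=\ve(K,\gamma)\in(0,\delta)$ with the following property. Let $\theta$ be $\gamma$-H\"older (for example, constant), let $\psi$ be non-increasing, and let $f:(0,\infty)\to(0,\infty)$ be such that
\begin{equation}\label{e:gauge}
r^{-\delta}f(r)\text{ is non-increasing}\quad\text{and}\quad r^{\ve-\delta}f(r)\text{ is non-decreasing}.
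\end{equation}
Then
\[
\cH^f\big(K\cap W_d(\psi,\theta)\big)=
\begin{cases}
0&\text{if }\sum_{q\ge1} q^{\delta}\psi(q)^{d-\delta}f\big(\psi(q)/q\big)<\infty,\\[1ex]
\cH^f(K)&\text{if }\sum_{q\ge1} q^{\delta}\psi(q)^{d-\delta}f\big(\psi(q)/q\big)=\infty.
\end{cases}
\]
\end{theorem}

Lying in no hyperplane is equivalent to strong irreducibility; see \cite{BHZ2}. Condition \eqref{e:gauge} holds for $f(r)=r^s$ with $\delta-\ve\le s\le\delta$.

\begin{corollary}\label{c:main}
Let $K,\gamma,\ve,\theta$ be as in Theorem \ref{t:main}, and define $\alpha>1/d$ by $s(\alpha)=\delta-\ve$.
\begin{enumerate}
\item If $1/d\le\tau(\psi)<\alpha$, then $\hdim(K\cap W_d(\psi,\theta))=s(\tau(\psi))$.
\item If $1/d<\tau<\alpha$, then $\cH^{s(\tau)}(K\cap E_d(\tau,\theta))=\infty$.
\item $\hdim(K\cap\VWA_d(\theta))=\hdim K$. This last statement holds even without the open set condition.
\end{enumerate}
\end{corollary}

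Part (3) answers a question of Yu \cite[Remark 9.4]{Yu} for all missing digits sets on the line. The thick case was settled in \cite{HL1}.

From now on $K$ is as in Theorem \ref{t:main}, and $\mu$ is the normalized restriction of $\cH^\delta$ to $K$. On the way to Theorem \ref{t:main} we show that the local counting property always holds.

\begin{theorem}\label{t:count}
There are $\alpha>1/d$ and $\beta>0$ such that $\mu$ has the $(\alpha,\beta,\theta)$-local counting property for every $\theta\in\R^d$, with constants independent of $\theta$.
\end{theorem}

The range of H\"older exponents in Theorem \ref{t:main} is optimal for every $K$.

\begin{theorem}\label{t:sharp}
For every $\psi:\N\to(0,\infty)$, however fast it decreases, there is a $\frac1{d+1}$-H\"older map $\theta$ with $\mu(W_d(\psi,\theta))>0$.
\end{theorem}

The main step is dynamical. Put $n=d+1$, let $Y$ be the space of translates of unimodular lattices in $\R^n$, and set
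\[
a(t)=\begin{pmatrix}t^{1/n}I_d&0\\0&t^{-d/n}\end{pmatrix},\qquad u(x)=\begin{pmatrix}I_d&x\\0&1\end{pmatrix}.
\]
The Lipschitz norm $\cS$ and the height $\hgt$ are defined in Section \ref{s:prelim}. The height of $y\in Y$ depends only on the underlying lattice, so the next bound is uniform in the translation.

\begin{theorem}\label{t:inv}
There is $c>0$ such that for all $F:Y\to\R$ with $\cS(F)<\infty$, all $y\in Y$, $t>0$ and $z\in\R^d$ with $|z|\le1$,
\[
\Big|\int F\big(u(z)a(t)u(x)y\big)\dif\mu(x)-\int F\big(a(t)u(x)y\big)\dif\mu(x)\Big|\ll\cS(F)\hgt(y)^n\,t^{-c}.
\]
\end{theorem}

\begin{remark}
For Lebesgue measure, effective equidistribution in $Y$ is due to Str\"ombergsson \cite{Str} when $n=2$ and to Kim \cite{Kim} in general. Its rate must depend on the Diophantine type of the translation. Approximate invariance has no such obstruction, and it is enough for counting.

We deduce Theorem \ref{t:inv} from the equidistribution theorems of \cite{BHZ2} in the space of lattices. At time $t$, an average over $\mu$ is almost constant on pieces of each torus fibre of volume about $1/t$. We show that the set of starting points where invariance fails has measure much smaller than $1/t$, so it misses most fibres entirely. The idea of turning large Fourier coefficients into concentration and then working backwards along the random walk comes from Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, and was adapted to $Y$ in \cite{Kim}. The gain beyond $1/t$ comes from Lemma \ref{l:local}(2).
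\end{remark}

\begin{remark}
The constant $\ve$ is not explicit, and we do not settle Conjecture BD away from $\tau=1$. Some restriction on $f$ is necessary. For the middle-third Cantor set and $\theta=0$, the lower bound $\delta/(1+\tau)$ of Levesley, Salp and Velani \cite{LSV} exceeds $s(\tau)$ when $\tau>1/(1-\delta)$. Also, our proof uses self-similarity, and does not apply to a general Ahlfors regular set with the local counting property.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{s:prelim} collects the results that we quote. Theorem \ref{t:inv} is proved in Sections \ref{s:local} and \ref{s:iteration}, and Theorem \ref{t:count} in Section \ref{s:count}. The two halves of Theorem \ref{t:main} occupy Sections \ref{s:conv} and \ref{s:div}. Corollary \ref{c:main} and Theorem \ref{t:sharp} are proved in the last two sections.

\section{Self-similar measures and spaces of lattices}\label{s:prelim}
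We write $|\cdot|$ for the Euclidean norm of a vector or matrix and for the diameter of a set. A vector of $\R^n$ is written $v=(v',v_n)$ with $v'\in\R^d$, and $e(s)=e^{2\pi is}$. Implied constants, and the positive constants $c,C$, may depend on the iterated function system.

\subsection{Self-similar sets}
Let $K$ be the attractor of finitely many contractions $\phi_i(x)=\rho_iO_ix+b_i$, $i\in\Lambda$, with $O_i\in\mathrm O(d)$. For a word $\omega=i_1\cdots i_j$ write
\begin{gather*}
\phi_\omega(x)=\phi_{i_1}\circ\dots\circ\phi_{i_j}(x)=\rho_\omega O_\omega x+b_\omega,\\
K_\omega=\phi_\omega(K),\qquad\mu_\omega=(\phi_\omega)_*\mu,\qquad p_\omega=\rho_\omega^\delta.
\end{gather*}
The relation $\sigma\succeq\omega$ means that $\omega$ is a prefix of $\sigma$. For $0<\rho\le1$, let $\Sigma(\rho)$ consist of the words $\sigma$ with $\rho_\sigma\le\rho$ that have no proper prefix with this property. Then $\rho_\sigma\asymp\rho$ on $\Sigma(\rho)$, and
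\[
p_\omega\mu_\omega=\sum_{\sigma\in\Sigma(\rho),\,\sigma\succeq\omega}p_\sigma\mu_\sigma\qquad(\rho\le\rho_\omega).
\]
By the open set condition \cite{Hut}, $\mu$ is $\delta$-Ahlfors regular, and a set of diameter $O(\rho)$ meets $O(1)$ of the sets $K_\sigma$, $\sigma\in\Sigma(\rho)$. We refer to the latter fact as \emph{bounded overlap}. By \cite[Theorem 2.3]{KLW}, there is $\kappa\in(0,1]$ such that
\begin{equation}\label{e:decay}
\mu\{x:\operatorname{dist}(x,\Pi)\le r\}\ll r^\kappa\quad\text{for every affine hyperplane }\Pi\text{ and every }r>0.
\end{equation}

\subsection{Lattices and their translates}
Let $G=\mathrm{SL}_n(\R)$ and let $X$ be the space of unimodular lattices in $\R^n$. The fibre of $Y$ over $\Delta\in X$ is the torus $\R^n/\Delta$. The invariant probability measures $m_X,m_Y$ are preserved by all linear maps of determinant $\pm1$, and $m_Y$ is also preserved by translations. Functions on $X$ are regarded as functions on $Y$. In particular this applies to
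\[
\hgt(\Delta):=\max\big(\{1\}\cup\{|v|^{-1}:v\in\Delta\setminus\{0\}\}\big).
\]
Siegel's formula \cite{Siegel} states that $\int_X\sum_{v\in\Delta\setminus\{0\}}\varphi(v)\dif m_X=\int_{\R^n}\varphi$ for Borel $\varphi\ge0$. The same holds with the dual lattice $\Delta^*$ in place of $\Delta$.

For $F:Y\to\R$, let $\cS(F)$ be the least $L$ such that $|F|\le L$ and
\[
|F(gy+\zeta)-F(y)|\le L(|g-I|+|\zeta|)\qquad(g\in G,\ \zeta\in\R^n,\ y\in Y).
\]
Composition with $y\mapsto g_0y+\zeta_0$ multiplies $\cS(F)$ by at most $C|g_0||g_0^{-1}|(1+|\zeta_0|)$. Composition with an orthogonal map preserves $\cS(F)$. The fibrewise supremum
\[
F^*(\Delta):=\sup_{\xi\in\R^n}|F(\Delta+\xi)|
\]
satisfies $\cS(F^*)\le\cS(F)$, and so does the fibrewise mean of $F$.

To a similarity $\phi(x)=\rho Ox+b$ attach $k_\phi=\operatorname{diag}(O,1)$ and $g_\phi=k_\phi^{-1}a(1/\rho)u(b)$. We write $k_\omega,g_\omega$ when $\phi=\phi_\omega$. Then $g_{\omega\sigma}=g_\sigma g_\omega$ and
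\begin{equation}\label{e:cocycle}
a(t)u(\phi_\omega(x))=k_\omega\,a(t\rho_\omega)u(x)\,g_\omega.
\end{equation}
It follows that, for $x\in K_\omega$ and $t\asymp1/\rho_\omega$,
\begin{equation}\label{e:height}
\hgt(a(t)u(x)\Delta)\asymp\hgt(g_\omega\Delta)\ll\rho_\omega^{-1}\hgt(\Delta).
\end{equation}

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{BHZ2}}]\label{t:BHZ}
Let $\lambda$ be a probability measure on the similarities of $\R^d$ which has a finite exponential moment, preserves no proper affine subspace, and satisfies $\mu=\int\phi_*\mu\dif\lambda(\phi)$. There are $c>0$ and $l\in\N$ such that for smooth $F$ on $X$, $\Delta\in X$ and $t>1$,
\[
\Big|\int F(a(t)u(x)\Delta)\dif\mu(x)-m_X(F)\Big|\ll\|F\|_{C^l}\inj(\Delta)^{-1}t^{-c},
\]
where $\inj$ is the injectivity radius. If $\lambda$-almost every $\phi$ preserves orientation, then also, for $j\ge1$,
\[
\Big|\int F(g_{\phi_j}\cdots g_{\phi_1}\Delta)\dif\lambda^{\otimes j}-m_X(F)\Big|\ll\|F\|_{C^l}\inj(\Delta)^{-1}e^{-cj}.
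\]
\end{theorem}

We apply this as follows. Draw letters independently with probabilities $p_i$, and stop at the first non-empty word $\omega(1)$ with $\det O_{\omega(1)}=1$. Its length has an exponential tail, and $\E\mu_{\omega(1)}=\mu$. An affine subspace preserved by almost every $\phi_{\omega(1)}$ would carry $\mu$. Hence the law of $\phi_{\omega(1)}$ satisfies the hypotheses. Let $\omega(j)$ be the concatenation of $j$ independent copies of $\omega(1)$.

We have $\inj(\Delta)\gg\hgt(\Delta)^{-n}$ by \cite[Proposition 3.5]{KM}. Mollifying $F$ at scale $r$ changes it by $O(r\cS(F))$ and gives $C^l$-norm $O(r^{-l}\cS(F))$. After decreasing $\kappa$, we therefore obtain, for $F:X\to\R$, every word $\omega$ and all $t>0$,
\begin{align}
\Big|\int F(a(t)u(x)\Delta)\dif\mu_\omega(x)-m_X(F)\Big|&\ll\cS(F)\hgt(g_\omega\Delta)^n(t\rho_\omega)^{-\kappa},\label{e:equi}\\
\big|\E F(g_{\omega(j)}\Delta)-m_X(F)\big|&\ll\cS(F)\hgt(\Delta)^ne^{-\kappa j}.\label{e:walk}
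\end{align}
Here \eqref{e:equi} uses \eqref{e:cocycle}. Siegel's formula gives $m_X\{\hgt>H\}\ll H^{-n}$. Applying \eqref{e:equi} to a Lipschitz cutoff in $\hgt/H$, we get
\begin{equation}\label{e:cusp}
\mu_\omega\{x:\hgt(a(t)u(x)\Delta)>H\}\ll H^{-n}+\hgt(g_\omega\Delta)^n(t\rho_\omega)^{-\kappa}.
\end{equation}

\section{Proof of Theorem \ref{t:inv}: local structure of large values}\label{s:local}
In this section and the next, $D$ is a large parameter and
\[
M=D^{J_1},\qquad N=M^2,\qquad T_0=N^{J_2}.
\]
The constants $J_1,J_2$ are large in terms of the iterated function system, and $D$ is large in terms of them. We write $a\lesssim b$ if $a\le D^Cb$ with $C$ \emph{independent of $J_1$ and $J_2$}.

Let $\cF$ be the class of functions $F:Y\to\R$ with $\cS(F)\le1$ such that:
\begin{itemize}
\item[(F1)] $F=F_0\circ u(z_0)-F_0$ for some $|z_0|\le1$ and some continuous $F_0$ with $|F_0|\le1$;
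\item[(F2)] for $y$ in the fibre over $\Delta$, we have $F(y+\zeta)=\sum_{w\in\Delta^*,\,0<|w|\le D}F_w(y)e(w\cdot\zeta)$.
\end{itemize}
The Fourier coefficients satisfy $|F_w|\le1$. The class is stable under $F\mapsto F\circ k$ for $k=\operatorname{diag}(O,1)$, $O\in\mathrm O(d)$. Put
\[
P_tF(y):=\int F(a(t)u(x)y)\dif\mu(x).
\]
For $F\in\cF$ and $t\ge1$, conjugating by $a(t)u(x)$ gives
\begin{equation}\label{e:cont}
|P_tF(gy+\zeta)-P_tF(y)|\ll t|g-I|+t^{1/n}|\zeta|.
\end{equation}

\subsection{Linearization}
Let $\fg=\mathfrak{sl}_n(\R)$. For $h\in\fg$, let $\pi_xh\in\R^d$ be the upper right block of $u(x)hu(-x)$. For $\zeta\in\R^n$, let $\ell_x\zeta=\zeta'+\zeta_nx$. In terms of the blocks of $h$,
\[
\pi_xh=h_{12}+(h_{22}I_d-h_{11})x-(h_{21}x)\,x.
\]
Thus the maps $x\mapsto\pi_xh$ include all affine maps of $\R^d$ and, if $d=1$, all quadratic polynomials.

Let $0<r\le1$. A pair of points is \emph{$r$-generic} if their distance is at least $r$. A triple is \emph{$r$-generic} if its three pairs are and, when $d\ge2$, each point is at distance at least $r$ from the line through the other two.

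\begin{lemma}\label{l:generic}
Let $j\in\{2,3\}$.
\begin{enumerate}
\item Let $(x_1,\dots,x_j)$ be $r$-generic and lie in a fixed bounded set. Then $(\pi_{x_1},\dots,\pi_{x_j}):\fg\to\R^{jd}$ has a right inverse of norm $\ll r^{-2}$, and $|\zeta|\ll r^{-1}(|\ell_{x_1}\zeta|+|\ell_{x_2}\zeta|)$ for all $\zeta$.
\item Let $x_1,\dots,x_j$ be independent with law $\nu_\rho:=\sum_{\sigma\in\Sigma(\rho)}p_\sigma\delta_{b_\sigma}$. They fail to be $r$-generic with probability $\ll(r+\rho)^\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $i$ there is a scalar polynomial with coefficients $O(r^{-2})$ which equals $1$ at $x_i$ and vanishes at the other points. It can be taken affine if $d\ge2$ and of degree at most two if $d=1$. This gives the right inverse. The bound on $\zeta$ follows from $\ell_{x_1}\zeta-\ell_{x_2}\zeta=\zeta_n(x_1-x_2)$. Part (2) follows from \eqref{e:decay}, since $b_\sigma$ is within $O(\rho)$ of every point of $K_\sigma$.
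\end{proof}

We shall combine (1) with the following consequence of Fubini's theorem. Suppose a linear map onto $\R^m$ has a right inverse of norm at most $R$. Then it sends the uniform distribution on a product of balls of radii $\asymp M$ to a measure with density $\ll(R/M)^m$.

For the rest of this section fix $F\in\cF$, $t\ge T_0$ and $y\in Y$ with $\hgt(y)\le2D$. For $|h|\le4M$ and $|\zeta|\le N^2$, define
\[
\Phi(h,\zeta):=P_tF\big(\exp(h/t)y+t^{-1/n}\zeta\big),\qquad y_x:=a(t)u(x)y.
\]
Conjugation by $a(t)u(x)$ sends $\exp(h/t)$ to $u(\pi_xh)+O(M^2/t)$, which equals $(I+O(M^3/t))u(\pi_xh)$. Also $a(t)u(x)t^{-1/n}\zeta=(\ell_x\zeta,\zeta_n/t)$. Since $t\ge N^5$, we get
\begin{equation}\label{e:linear}
\Phi(h,\zeta)=\int F\big(u(\pi_xh)y_x+(\ell_x\zeta,0)\big)\dif\mu(x)+O(1/N).
\end{equation}

\subsection{Large values are sparse}
The next lemma says that, on a set where $\Phi$ is large, $\ell_x\zeta$ is often determined by $\pi_xh$. Integer parts are taken coordinatewise.

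\begin{lemma}\label{l:corr}
Let $(h,\zeta)$ be a random variable such that $|h|\le4M$, $|\zeta|\le N^2$ and $|\Phi(h,\zeta)|>1/D$ almost surely. Put $\nu=\nu_{N^{-3}}$. There are Borel maps $\varphi_x:\R^d\to\Z^d$, indexed by the atoms of $\nu$, such that
\[
\int\PP\big(\lfloor\ell_x\zeta\rfloor=\varphi_x(\pi_xh)\big)\dif\nu(x)\gtrsim1.
\]
Consequently, there is a $D^{-C}$-generic triple $(x_1,x_2,x_3)$ with
\begin{equation}\label{e:triple}
\PP\big(\lfloor\ell_{x_i}\zeta\rfloor=\varphi_{x_i}(\pi_{x_i}h)\text{ for }i=1,2,3\big)\gtrsim1.
\end{equation}
\end{lemma}
\begin{proof}
Let $\varsigma$ be the sign of $\Phi(h,\zeta)$, and define a function on $Y$ by
\[
\Psi_x(y'):=\E\big[\varsigma F\big(u(\pi_xh)y'+(\ell_x\zeta,0)\big)\big].
\]
For bounded $x,x'$ we have $\cS(\Psi_x)\ll N^3$ and $|\Psi_x-\Psi_{x'}|\ll N^2|x-x'|$. By \eqref{e:linear},
\begin{align*}
\frac1D&\le\sum_{\sigma\in\Sigma(N^{-3})}p_\sigma\int\Psi_{b_\sigma}^*(y_x)\dif\mu_\sigma(x)+O(1/N)\\
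&=\int m_X(\Psi_x^*)\dif\nu(x)+O(1/N).
\end{align*}
The second line is \eqref{e:equi}. Its error term is $O(N^{3+4n}(t/N^3)^{-\kappa})$ by \eqref{e:height}, and this is $O(1/N)$ for $J_2$ large.

Fix $x$ and condition on $z=\pi_xh$. Put
\[
\Theta_z(w')=\E[\varsigma\, e(w'\cdot\ell_x\zeta)\mid z],\qquad m(z)=\max_{v\in\Z^d}\PP(\lfloor\ell_x\zeta\rfloor=v\mid z),
\]
and let $\varphi_x(z)$ attain the maximum. By (F2),
\[
\Psi_x^*(\Delta)\le\E\sum_{w\in(u(z)\Delta)^*,\,0<|w|\le D}|\Theta_z(w')|.
\]
The invariance of $m_X$ and Siegel's formula give $m_X(\Psi_x^*)\le\E\int_{|w|\le D}|\Theta_z(w')|\dif w$.

Choose a Schwartz function $\vartheta\ge0$ on $\R^d$ which is at least $1$ on the unit ball and whose Fourier transform is supported in the unit ball. Expanding the square, we find that $\int|\Theta_z(w')|^2\vartheta(w'/D)\dif w'$ is at most $CD^d$ times the probability that two conditionally independent copies of $\ell_x\zeta$ are within distance $1$. That probability is $\ll m(z)$. Two applications of the Cauchy--Schwarz inequality now give
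\[
1\lesssim\int\E\,m(z)^{1/2}\dif\nu(x)\le\Big(\int\E\,m(z)\dif\nu(x)\Big)^{1/2},
\]
which is the first assertion.

By H\"older's inequality, the average of the probability in \eqref{e:triple} with respect to $\nu^{\otimes3}$ is $\gtrsim1$. By Lemma \ref{l:generic}(2), the triples that are not $D^{-C}$-generic contribute at most half of this, provided that $C$ and then $J_1$ are large.
\end{proof}

\begin{lemma}\label{l:local}
Let $\mathbf P$ be the uniform distribution on $\{h\in\fg:|h|\le4M\}$.
\begin{enumerate}
\item The set $\{|\zeta|\le N^2:|\Phi(0,\zeta)|>1/D\}$ is covered by $\lesssim1$ unit balls.
\item The set $\cB(y):=\{|h|\le4M:\sup_{|\zeta|\le N^2}|\Phi(h,\zeta)|>2/D\}$ satisfies $\mathbf P(\cB(y))\lesssim M^{-\kappa/12}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Lemma \ref{l:corr} with $h=0$ and with $\zeta$ uniform on a maximal $1$-separated subset $Z$ of the given set. By Lemma \ref{l:generic}(1), the event in \eqref{e:triple} confines $\zeta$ to a set of diameter $\lesssim1$. Such a set contains $\lesssim1$ points of $Z$. Hence $\#Z\lesssim1$.

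(2) Put $\beta=\mathbf P(\cB(y))$ and suppose $\beta>0$. Choose a Borel map $h\mapsto\zeta(h)$ on $\cB(y)$ with $|\Phi(h,\zeta(h))|>2/D$. Apply Lemma \ref{l:corr} with $h$ uniform on $\cB(y)$, and write $\pi_i,\ell_i,\varphi_i$ for the maps attached to $x_i$. We obtain a set $\cB'\subset\cB(y)$ with $\mathbf P(\cB')\gtrsim\beta$ on which
\[
v(h):=\big(\varphi_i(\pi_ih)\big)_{i\le3}=\big(\lfloor\ell_i\zeta(h)\rfloor\big)_{i\le3}.
\]
Let $\mathcal V=\{(\lfloor\ell_i\zeta\rfloor)_{i\le3}:\zeta\in\R^n\}$. By Lemma \ref{l:generic}(1), any two entries of an element of $\mathcal V$ leave $\lesssim1$ possibilities for the third.

Let $\lambda_i$ be the image under $\varphi_i$ of the uniform distribution on a ball of radius $CM$ containing all values of $\pi_ih$. The law of $(\pi_ih)_{i\le3}$ under $\mathbf P$ has density $\lesssim M^{-3d}$. Therefore
\[
m_v:=\mathbf P\{h\in\cB':v(h)=v\}\lesssim\lambda_1(v_1)\lambda_2(v_2)\lambda_3(v_3).
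\]
The inequality of arithmetic and geometric means gives
\[
\sum_{v\in\mathcal V}m_v^{2/3}\lesssim\sum_{i<j}\ \sum_{v\in\mathcal V}\lambda_i(v_i)\lambda_j(v_j)\lesssim1.
\]
Since $\sum_vm_v\gtrsim\beta$, some $v$ has $m_v\gtrsim\beta^3$. On the corresponding set of $h$, the vectors $\zeta(h)$ lie in a set of diameter $\lesssim1$. Cut the latter into $\lesssim1$ pieces of diameter $D^{-2}$. By \eqref{e:cont}, there is a single $\zeta_0$ such that $|\Phi(h,\zeta_0)|>1/D$ on a set of $\mathbf P$-measure $\gtrsim\beta^3$. Thus
\begin{equation}\label{e:second}
\beta^3\lesssim\int\Phi(h,\zeta_0)^2\dif\mathbf P(h).
\end{equation}

Put $\tilde y_x=y_x+(\ell_x\zeta_0,0)$. The matrices $u(z)$ fix $\R^d\times\{0\}$ pointwise. So by \eqref{e:linear}, the last integral is, up to $O(1/N)$, the $\mu\times\mu$-average of
\[
I(x,x')=\int F\big(u(\pi_xh)\tilde y_x\big)F\big(u(\pi_{x'}h)\tilde y_{x'}\big)\dif\mathbf P(h).
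\]
Suppose $|x-x'|\ge M^{-1/4}$. There is $h_0\in\fg$ with $\pi_xh_0=z_0$, $\pi_{x'}h_0=0$ and $|h_0|\ll M^{1/2}$. By (F1), the integrand is $U(h+h_0)-U(h)$, where
\[
U(h)=F_0\big(u(\pi_xh)\tilde y_x\big)F\big(u(\pi_{x'}h)\tilde y_{x'}\big),\qquad|U|\le1.
\]
Hence $|I(x,x')|\ll|h_0|/M\ll M^{-1/2}$. The remaining pairs have measure $\ll M^{-\kappa/4}$ by \eqref{e:decay}. Now \eqref{e:second} gives $\beta^3\lesssim M^{-\kappa/4}$.
\end{proof}

\section{Proof of Theorem \ref{t:inv}: iteration}\label{s:iteration}
For $F\in\cF$ put
\[
\Omega(F,t,\lambda):=\{y\in Y:\hgt(y)\le D,\ |P_tF(y)|>\lambda\}.
\]

\begin{proposition}\label{p:step}
If $t\ge T_0$ and $\lambda\ge1/D$, then
\[
t\,m_Y\big(\Omega(F,t,4\lambda)\big)\le\frac1D\max_{\sigma\in\Sigma(1/N)}t\rho_\sigma\,m_Y\big(\Omega(F\circ k_\sigma,t\rho_\sigma,\lambda)\big).
\]
\end{proposition}
\begin{proof}
Denote the set on the left by $\Omega$ and those on the right by $\Omega_\sigma$. Choose $\sigma\in\Sigma(1/N)$ at random with probability $p_\sigma$, and put $F_\sigma=P_{t\rho_\sigma}(F\circ k_\sigma)$. By \eqref{e:cocycle}, $P_tF(y)=\E F_\sigma(g_\sigma y)$. For $y\in\Omega$, \eqref{e:height} and \eqref{e:cusp} give
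\[
\PP\big(\hgt(g_\sigma y)>D/2\big)\le C(D^{-n}+D^nN^{-\kappa})\le\lambda.
\]
Since $|F_\sigma|\le1$, each $y\in\Omega$ belongs with probability at least $\lambda$ to
\[
\Omega'_\sigma:=\{y\in\Omega:\hgt(g_\sigma y)\le D/2,\ |F_\sigma(g_\sigma y)|>2\lambda\}.
\]
So $\E\,m_Y(\Omega'_\sigma)\ge\lambda\,m_Y(\Omega)$.

\smallskip
\noindent\textbf{Step 1}: thickening. Let $\fp_\sigma=\ker\pi_{b_\sigma}$ and $e_\sigma=(-b_\sigma,1)$. Given $\sigma$, consider the random affine map
\[
\Xi y=\exp(h/t)y+t^{-1/n}s\,e_\sigma.
\]
Here $h$ is uniform in the ball of radius $M$ of $\fp_\sigma$, and $s$ is independent of $h$ and uniform in $[-N/D^2,N/D^2]$. We have $|g_\sigma hg_\sigma^{-1}|\ll M$, because the only block expanded by $a(1/\rho_\sigma)$ vanishes. Also $g_\sigma e_\sigma=(0,\rho_\sigma^{d/n})$. So \eqref{e:cont} gives
\[
|F_\sigma(g_\sigma\Xi y)-F_\sigma(g_\sigma y)|\le C\rho_\sigma(M+|s|)\le\lambda,
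\]
and moreover $\hgt(g_\sigma\Xi y)\le2\hgt(g_\sigma y)$. Thus $\Xi\Omega'_\sigma\subset g_\sigma^{-1}\Omega_\sigma$ for every value of $\Xi$.

Let $\Xi'$ be an independent copy of $\Xi$ with the same $\sigma$, and with parameters $h',s'$. The Cauchy--Schwarz inequality, applied to the average over $\Xi$ of the indicator of $\Xi\Omega'_\sigma$, gives
\[
m_Y(\Omega'_\sigma)^2\le m_Y(\Omega_\sigma)\,\E\big[m_Y(\Xi\Omega\cap\Xi'\Omega)\mid\sigma\big].
\]
Define $S\varphi(y)=\E\,\varphi(\Xi'^{-1}\Xi y)$, the average being also over $\sigma$. This operator is self-adjoint on $L^2(m_Y)$, and we have shown that
\begin{equation}\label{e:CS1}
\lambda^2m_Y(\Omega)^2\le\max_\sigma m_Y(\Omega_\sigma)\cdot\langle S1_\Omega,1_\Omega\rangle.
\end{equation}
Let $y,y_1,y_2$ be the first three positions of the Markov chain defined by $S$. Then
\begin{equation}\label{e:CS2}
\begin{split}
\langle S1_\Omega,1_\Omega\rangle^2&\le m_Y(\Omega)\int_\Omega(S1_\Omega)^2\dif m_Y=m_Y(\Omega)\langle S(1_\Omega S1_\Omega),1_\Omega\rangle\\
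&\le m_Y(\Omega)^2\sup_{y\in\Omega}\PP(y_1,y_2\in\Omega).
\end{split}
\end{equation}

\smallskip
\noindent\textbf{Step 2}: the probability of two returns. Fix $y\in\Omega$. Condition on the data $\sigma_i,h_i,h_i'$ of both steps, $i=1,2$. We have
\[
y_1=\exp(-h_1'/t)\exp(h_1/t)y+t^{-1/n}(s_1-s_1')\exp(-h_1'/t)e_{\sigma_1}.
\]
The first summand has height at most $2D$, and $|\exp(-h_1'/t)e_{\sigma_1}|\asymp1$. By Lemma \ref{l:local}(1), for each $s_1'$ the set of $s_1$ with $y_1\in\Omega$ has length $\lesssim1$. The same argument applies to the second step whenever $y_1\in\Omega$. So the conditional probability that $y_1,y_2\in\Omega$ is $\lesssim N^{-2}$.

Put $\tilde h=h_1-h_1'+h_2-h_2'$. We can write $y_2=g(\exp(\tilde h/t)y+t^{-1/n}\zeta)$ with $|g-I|\ll M^2/t^2$ and $|\zeta|\ll N$. By \eqref{e:cont}, $y_2\in\Omega$ is therefore impossible unless $\tilde h\in\cB(y)$. Hence
\[
\PP(y_1,y_2\in\Omega)\lesssim N^{-2}\,\PP(\tilde h\in\cB(y)).
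\]
Suppose that $(b_{\sigma_1},b_{\sigma_2})$ is $r$-generic. Then addition $\fp_{\sigma_1}\times\fp_{\sigma_2}\to\fg$ has a right inverse of norm $\ll r^{-2}$. Indeed, Lemma \ref{l:generic}(1) associates with $h\in\fg$, linearly, an element of $\fp_{\sigma_1}$ with the same image as $h$ under $\pi_{b_{\sigma_2}}$. So the conditional law of $h_1+h_2$, and hence that of $\tilde h$, has density $\ll(r^2M)^{-\dim\fg}$. Lemmas \ref{l:generic}(2) and \ref{l:local}(2) give
\[
\PP(\tilde h\in\cB(y))\lesssim(r+1/N)^\kappa+r^{-2n^2}M^{-\kappa/12}.
\]
For $r=M^{-\kappa/(48n^2)}$ this is $\lesssim M^{-2c}$, with $c>0$ independent of $J_1,J_2$.

Combining this with \eqref{e:CS1} and \eqref{e:CS2}, we obtain
\[
m_Y(\Omega)\lesssim N^{-1}M^{-c}\max_\sigma m_Y(\Omega_\sigma).
\]
Since $\rho_\sigma\gg1/N$, the proposition follows when $J_1$ is large.
\end{proof}

Now fix $J_1$ and $J_2$. Put $c_1=1/(4J_1)$, so that $N^{2c_1}=D$, and put $T=T_0^{1+2/c_1}$.

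\begin{proposition}\label{p:max}
For $F\in\cF$ and $\Delta\in X$, let $\cM(\Delta)$ be the supremum of $|P_t(F\circ k)(\Delta+\xi)|$ over all $\xi\in\R^n$, $T\le t\le T^2$ and $k=\operatorname{diag}(O,1)$. Then $\cS(\cM)\ll T^2$ and $m_X(\cM)\ll1/D$.
\end{proposition}
\begin{proof}
The first bound follows from \eqref{e:cont}. For the second, we claim that
\[
t\,m_Y\big(\Omega(F,t,4^j/D)\big)\le T_0(T_0/t)^{c_1}\qquad(F\in\cF,\ j\ge0,\ 1\le t\le T_0N^j).
\]
This is trivial for $t\le T_0$. For $t>T_0$ it follows by induction on $j$ from Proposition \ref{p:step}, since $t/N^2\le t\rho_\sigma\le t/N$. Taking $j=\lceil2J_2(1+2/c_1)\rceil$, we get a constant $C_1$ independent of $D$ such that
\begin{equation}\label{e:small}
m_Y\big(\Omega(F,t,C_1/D)\big)\le\frac1{tT_0}\qquad(F\in\cF,\ T\le t\le T^2).
\end{equation}

The quantity $P_t(F\circ k)(y)$ is $O(1)$-Lipschitz in $(k,\log t)$. Choose a $1/D$-dense set of $\lesssim1$ such parameters. Suppose that $\hgt(\Delta)\le D$ and $\cM(\Delta)>C_2/D$, with $C_2$ a large constant. By \eqref{e:cont}, for one of the chosen parameters the set $\Omega(F\circ k,t,C_1/D)$ contains a ball of radius $t^{-1/n}/(2D)$ in the fibre over $\Delta$. This ball is embedded in the torus, so its volume is $\gtrsim1/t$. By \eqref{e:small} and Fubini's theorem, such $\Delta$ form a set of measure $\lesssim1/T_0$, which is less than $1/D$ as $J_1$ is large. Finally, $\cM\le1$ and $m_X\{\hgt>D\}\ll1/D$.
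\end{proof}

\begin{proof}[Completing the proof of Theorem \ref{t:inv}]
We may assume that $t$ is large. Define $D$ by $T=t^{c_2}$, where $c_2>0$ is a small constant. Let
\[
L=-\E\log\rho_{\omega(1)}>0,\qquad j=\lfloor L^{-1}\log(t/T^{3/2})\rfloor.
\]
The variable $\log\rho_{\omega(j)}$ is a sum of $j\asymp\log t$ independent identically distributed variables with an exponential moment. By Cram\'er's inequality, $t\rho_{\omega(j)}\in[T,T^2]$ outside an event of probability $\ll t^{-c}$. For $F\in\cF$, the identity $\mu=\E\mu_{\omega(j)}$, together with \eqref{e:cocycle}, \eqref{e:walk} and Proposition \ref{p:max}, gives
\[
|P_tF(y)|\le\E\,\cM(g_{\omega(j)}y)+O(t^{-c})\ll D^{-1}+T^2\hgt(y)^ne^{-\kappa j}+t^{-c}.
\]
If $c_2$ is small, this is $\ll\hgt(y)^nt^{-c'}$ for some $c'>0$.

Now let $F$ be any function with $\cS(F)\le1$, and let $F_X$ be its fibrewise mean. Choose a real Schwartz function $\vartheta$ on $\R^n$ of integral one whose Fourier transform is supported in $\{|w|\le1/2\}$. Put
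\[
F_1(y)=\int F(y+\xi/D)\vartheta(\xi)\dif\xi-F_X(y).
\]
Then $F=F_1+F_X+O(1/D)$ and $\cS(F_1)\ll1$. The frequencies of $F_1$ on each fibre satisfy $0<|w|\le D/2$. As $u(z)$ has operator norm at most $2$, a fixed positive multiple of $F_1\circ u(z)-F_1$ lies in $\cF$, and the previous paragraph applies to it. The function $F_X\circ u(z)-F_X$ is defined on $X$ and has mean zero, so \eqref{e:equi} applies to it. Adding these estimates proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{t:count}}\label{s:count}
In Sections \ref{s:count}--\ref{s:div}, $\theta$ is $\gamma$-H\"older with $1/n<\gamma\le1$. Implied constants and lower bounds on $Q$ may depend on $\gamma$ and on the H\"older constant of $\theta$. Exponents depend only on $\gamma$ and the iterated function system. Put
\[
y_t(x):=a(t)u(x)\big(\Z^n-(\theta(x),0)\big),\qquad H_\omega:=\hgt(g_\omega\Z^n).
\]
For $F:Y\to\R$, let $\overline F(y)$ be the average of $F(u(z)y)$ over $|z|\le1$.

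\begin{lemma}\label{l:holder}
There is $c_0\in(0,\kappa]$ such that, whenever $t\rho_\omega\ge1$,
\[
\Big|\int(F-\overline F)(y_t(x))\dif\mu_\omega(x)\Big|\ll\cS(F)\,\cE,\qquad\cE:=H_\omega^n(t\rho_\omega)^{-c_0}.
\]
\end{lemma}
\begin{proof}
Assume $\cS(F)=1$. Put $L=t\rho_\omega\le t$, $\iota=(\gamma-1/n)/2$ and $\rho=L^\iota/t\le\rho_\omega$. Decompose $\mu_\omega$ into the measures $\mu_\sigma$ with $\sigma\in\Sigma(\rho)$. On $K_\sigma$, replace $\theta$ by its value at one point. This translates $y_t(x)$ by $O(t^{1/n}\rho^\gamma)=O(L^{-\iota})$. By \eqref{e:cocycle} and Theorem \ref{t:inv}, with $c$ as there, the integral against $\mu_\sigma$ is thus
\[
O(L^{-\iota}+H_\sigma^nL^{-c\iota}).
\]
We use this when $H_\sigma^n\le L^{c\iota/2}$. By \eqref{e:height} and \eqref{e:cusp}, the other words have relative weight $\ll L^{-c\iota/2}+H_\omega^nL^{-\kappa(1-\iota)}$.
\end{proof}

Fix $H\ge1$ with $m_X\{\hgt\le H\}\ge1/2$. By Mahler's compactness criterion, we can fix $R\ge1$ such that every $y\in Y$ of height at most $2H$ meets every ball of radius $R/4$. To $Q\ge R$ and $\eta>0$ we attach
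\begin{equation}\label{e:param}
t=(Q/R)^{n/d},\qquad\varrho=t^{1/n}\eta,\qquad V=Q\eta^d=R\varrho^d,\qquad r=\frac\eta Q=\frac\varrho{Rt}.
\end{equation}
The points of $y_t(x)$ are $(t^{1/n}(qx+\bp-\theta(x)),Rq/Q)$ with $(\bp,q)\in\Z^n$. Writing $A_Q(\eta)=K\cap A_Q(\eta,\theta)$, we see that a point $x\in K$ lies in $A_Q(\eta)$ exactly when $y_t(x)$ meets
\[
\mathcal R:=(-\varrho,\varrho)^d\times[R,2R).
\]
Let $A_Q^*(\eta)$ be the set of $x\in A_Q(\eta)$ with $\hgt(y_t(x))\le8H$.

\begin{proposition}\label{p:count}
Let $t\rho_\omega\ge1$ and let $\cE$ be as in Lemma \ref{l:holder}. Then
\begin{equation}\label{e:upper}
\mu_\omega(A_Q(\eta))\ll V+\cE^{d/n}.
\end{equation}
If $\varrho\le1$, then also
\begin{equation}\label{e:lower}
V\ll\mu_\omega(A_Q^*(\eta))+\cE/\varrho.
\end{equation}
\end{proposition}
\begin{proof}
For \eqref{e:upper}, we may increase $\eta$ so that $\varrho\ge\cE^{1/n}$. We may also suppose $\varrho\le1$, since otherwise the bound is trivial. Take an $O(1/\varrho)$-Lipschitz function $\varphi:\R^n\to[0,1]$ which equals $1$ on $\mathcal R$ and is supported in $[-2\varrho,2\varrho]^d\times[R/2,3R]$. Put $F(y)=\max_{v\in y}\varphi(v)$. Then $\cS(F)$ and $\cS(\overline F)$ are $O(1/\varrho)$.

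For each $v$, the set of $|z|\le1$ with $\varphi(u(z)v)\ne0$ has volume $O(\varrho^d)$, and it is empty unless $|v|\le C$. For $y$ over $\Delta$, it follows that
\[
\overline F(y)\ll\varrho^d\,\#\big(y\cap B(0,C)\big)\le\varrho^d\,\#\big(\Delta\cap B(0,2C)\big).
\]
Siegel's formula gives $m_X(\overline F^{\,*})\ll\varrho^d$. By Lemma \ref{l:holder} and \eqref{e:equi},
\[
\mu_\omega(A_Q(\eta))\le\int\overline F^{\,*}(a(t)u(x)\Z^n)\dif\mu_\omega(x)+O(\cE/\varrho)\ll\varrho^d+\cE/\varrho\ll\varrho^d.
\]

For \eqref{e:lower}, take instead $\varphi$ vanishing outside $\mathcal R$ and equal to $1$ on $[-\varrho/2,\varrho/2]^d\times[5R/4,7R/4]$. Let $F(y)$ be $\max_{v\in y}\varphi(v)$ multiplied by a Lipschitz cutoff which equals $1$ for $\hgt(y)\le4H$ and $0$ for $\hgt(y)\ge8H$. Then $\cS(F)\ll1/\varrho$, and $F(y_t(x))$ is at most the indicator of $A_Q^*(\eta)$ on $K$.

If $\hgt(y)\le2H$, then $y$ has a point $v$ within $R/4$ of $(0,3R/2)$. Every $z$ within $\varrho/(4R)$ of $-v'/v_n$ satisfies $|z|\le1$ and $F(u(z)y)=1$. So $\overline F\gg\varrho^d$ on $\{\hgt\le2H\}$. By \eqref{e:equi} applied to a cutoff, $y_t(x)$ lies in this set with $\mu_\omega$-probability at least $1/2-O(\cE)$. Lemma \ref{l:holder} now gives \eqref{e:lower}.
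\end{proof}

Put $c_3=c_0/(4n)$ and fix $0<\ve_0<\min\{\gamma-1/n,\ \kappa c_3\}$. Call $(Q,\eta)$ \emph{admissible} if $Q^{-\ve_0}\le V\le1$. For admissible pairs with $Q$ large we have $t\ge Q$ and $\varrho\gg V\ge t^{-\ve_0}$. Consequently, as $Q\to\infty$,
\begin{equation}\label{e:adm}
t^{-\gamma}=o(\eta),\qquad t^{-c_0/2}=o(\varrho^n),\qquad t^{-\kappa c_3}=o(V).
\end{equation}
If $\rho_\omega\ge t^{-c_3}$, then $\cE\ll\rho_\omega^{-n-1}t^{-c_0}\le t^{-c_0/2}$ by \eqref{e:height}. For such $\omega$, Proposition \ref{p:count} yields
\begin{equation}\label{e:twosided}
V\ll\mu_\omega(A_Q^*(\eta/2))\le\mu_\omega(A_Q(2\eta))\ll V.
\end{equation}

\begin{proof}[Completing the proof of Theorem \ref{t:count}]
Take $\gamma=1$, $\alpha=(1+\ve_0)/d$ and $\beta=c_3/2$. For constant $\theta$, nothing above depends on $\theta$. Let $B$ be a ball centred on $K$ with $|B|\ge Q^{-\beta}$, and put $\rho=\min\{|B|,1\}$. Then $B$ contains some $K_\omega$ with $\rho_\omega\asymp\rho$, and meets $O(1)$ sets $K_\omega$ with $\omega\in\Sigma(\rho)$. All these words have $p_\omega\asymp\mu(B)$ and, for large $Q$, $\rho_\omega\ge t^{-c_3}$. The theorem follows from \eqref{e:twosided}.
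\end{proof}

\section{Proof of Theorem \ref{t:main}: the convergence part}\label{s:conv}
Let $c_*=1/(8\max\{1,|K|\})$. Suppose that $(Q,\eta)$ is admissible, $Q$ is large and $\sigma\in\Sigma(c_*r)$. For $q<2Q$, the map $x\mapsto qx-\theta(x)$ varies on $K_\sigma$ by at most $\eta/4+O(r^\gamma)$. This is less than $\eta/2$ by \eqref{e:adm}, since $r\le1/t$. Hence
\begin{equation}\label{e:stable}
K_\sigma\cap A_Q(\eta')\ne\varnothing\quad\Longrightarrow\quad K_\sigma\subset A_Q(2\eta')\qquad(\eta'\ge\eta/2).
\end{equation}

We require $\ve\le\ve_0/4$ and $\ve<\delta$. One more condition will be imposed in the next section. Multiply $f$ by a constant so that $f(1)=1$, and put
\[
\chi(r)=r^{-\delta}f(r),\qquad\Gamma(Q,\eta)=V\chi(r)=Q^nr^d\chi(r).
\]
By \eqref{e:gauge}, $\chi(\rho)\le\chi(r)\le(\rho/r)^\ve\chi(\rho)$ for $r\le\rho$. In particular, $r\mapsto r^d\chi(r)$ is a continuous increasing bijection of $(0,\infty)$. The $q$-th term of the series in Theorem \ref{t:main} is $q^d$ times the value of this function at $\psi(q)/q$. By dyadic condensation, the series converges if and only if
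\begin{equation}\label{e:dyadic}
\sum_m\Gamma(2^m,\psi(2^m))<\infty.
\end{equation}
When $V=Q^{-\ve_0}$ we have $r\ge Q^{-3}$, and so $\chi(r)\le Q^{3\ve}$. By monotonicity in $\eta$,
\begin{equation}\label{e:negl}
\Gamma(Q,\eta)\le Q^{-\ve_0/4}\quad\text{whenever}\quad Q\eta^d\le Q^{-\ve_0}.
\end{equation}

Assume \eqref{e:dyadic}, and set $\eta_m=\max\{\psi(2^m),2^{-m(1+\ve_0)/d}\}$. Let $V_m,r_m$ be attached to $(2^m,\eta_m)$ by \eqref{e:param}. By \eqref{e:negl}, $\sum_m\Gamma(2^m,\eta_m)<\infty$. Since $\chi\ge1$ on $(0,1]$, the pair $(2^m,\eta_m)$ is admissible for large $m$.

By \eqref{e:stable} and \eqref{e:twosided}, the words $\sigma\in\Sigma(c_*r_m)$ for which $K_\sigma$ meets $A_{2^m}(\eta_m)$ satisfy $\sum p_\sigma\ll V_m$. So
\[
\sum f(|K_\sigma|)\ll V_m\chi(r_m)=\Gamma(2^m,\eta_m).
\]
Since $K\cap W_d(\psi,\theta)\subset\limsup_mA_{2^m}(\eta_m)$, this set has $\cH^f$-measure zero.\qed

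\section{Proof of Theorem \ref{t:main}: the divergence part}\label{s:div}
\subsection{A well distributed family of branches}
As in \cite{HL2}, we discard branches whose lattices are too high in the cusp. Here this is done at all intermediate scales. At the smallest scales, the height condition in $A_Q^*$ takes the place of the simplex lemma used in \cite{HL1} for $\theta=0$.

\begin{proposition}\label{p:good}
There is $\ve_1>0$ with the following property. For every word $\omega$ and every admissible $(Q,\eta)$ with $Q$ large in terms of $\omega$, there is a set $\cG\subset\Sigma(c_*r)$ of proper extensions of $\omega$ such that:
\begin{enumerate}
\item $K_\sigma\subset A_Q(\eta)$ for all $\sigma\in\cG$;
\item $\sum_{\sigma\in\cG}p_\sigma\gg Vp_\omega$;
\item $\sum_{\sigma\in\cG,\,\sigma\succeq\upsilon}p_\sigma\ll p_\upsilon\big(V+(r/\rho_\upsilon)^{\ve_1}\big)$ for every word $\upsilon$.
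\end{enumerate}
The implied constants do not depend on $\omega$.
\end{proposition}
\begin{proof}
Put $L_\upsilon=t\rho_\upsilon$ and $L_*=C_*V^{-2/c_0}$, where $C_*\ge1$ is a large constant. Call $\upsilon$ \emph{high} if $L_\upsilon\ge L_*$ and $H_\upsilon^n>L_\upsilon^{c_0/2}$. Let $\cG$ consist of the words $\sigma\in\Sigma(c_*r)$ which extend $\omega$, have no high prefix, and are such that $K_\sigma$ meets $A_Q^*(\eta/2)$. Then (1) follows from \eqref{e:stable}.

Without the condition on prefixes, (2) would follow from \eqref{e:twosided}. We estimate the weight removed by that condition. Since $H_\upsilon\ll1/\rho_\upsilon$, a high word satisfies $\rho_\upsilon\le t^{-c_3}$ when $Q$ is large. Let $L$ be the power of two with $L\le L_\upsilon<2L$. By \eqref{e:height}, every $x\in K_\upsilon$ satisfies
\[
\hgt(a(t/L)u(x)\Z^n)^n\gg L^{c_0/2}.
\]
By \eqref{e:cusp}, the removed weight, divided by $p_\omega$, is therefore
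\[
\ll\sum_{\substack{L\text{ dyadic}\\L_*/2\le L\le t^{1-c_3}}}\Big(L^{-c_0/2}+H_\omega^n(t\rho_\omega/L)^{-\kappa}\Big)\ll C_*^{-c_0/2}V+H_\omega^n\rho_\omega^{-\kappa}t^{-\kappa c_3}.
\]
Fix $C_*$ large, independently of $\omega$. The last term is $o(V)$ by \eqref{e:adm}, so (2) holds for large $Q$.

For (3), let $m(\upsilon)$ be the sum divided by $p_\upsilon$. We may assume that $\upsilon$ is a prefix of a word of $\cG$. Then $\upsilon$ is not high, and $1\ll\rho_\upsilon/r=RL_\upsilon/\varrho$.

\smallskip
\noindent\textbf{Case 1}: $L_\upsilon\ge L_*$. By (1) and \eqref{e:upper},
\[
m(\upsilon)\le\mu_\upsilon(A_Q(\eta))\ll V+L_\upsilon^{-c_0/4}.
\]
Also $1/\varrho\ll1/V\le L_\upsilon$, so $\rho_\upsilon/r\ll L_\upsilon^2$. Thus $m(\upsilon)\ll V+(r/\rho_\upsilon)^{c_0/8}$.

\smallskip
\noindent\textbf{Case 2}: $L_\upsilon\le1$. Here $|K_\upsilon|\ll1/t$, so $\theta$ varies by $O(\eta)$ on $K_\upsilon$ by \eqref{e:adm}. Fix $x_0\in K_\upsilon\cap A_Q^*(\eta/2)$. Let $x\in K_\upsilon\cap A_Q(\eta)$, with solution $(\bp,q)$. Then
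\[
t^{1/n}|qx_0+\bp-\theta(x_0)|\ll t^{1/n}(\eta+Q/t)\ll1.
\]
So $(\bp,q)$ gives a point of $y_t(x_0)$ of bounded norm. As $\hgt(y_t(x_0))\le8H$, only $O(1)$ pairs $(\bp,q)$ occur. Two points $x,x'\in K_\upsilon$ with the same pair satisfy $q|x-x'|\ll\eta$, that is, $|x-x'|\ll r$. By bounded overlap, $\upsilon$ has $O(1)$ extensions in $\cG$. Thus $m(\upsilon)\ll(r/\rho_\upsilon)^\delta$.

\smallskip
\noindent\textbf{Case 3}: $1<L_\upsilon<L_*$. Applying Case 2 to the extensions of $\upsilon$ in $\Sigma(1/t)$ gives $m(\upsilon)\ll\varrho^\delta$. On the other hand, $\rho_\upsilon/r\ll L_*/\varrho\ll\varrho^{-1-2d/c_0}$.

\smallskip
In all cases (3) holds with $\ve_1=\min\{c_0/8,\ \delta/(1+2d/c_0)\}$.
\end{proof}

\subsection{Combining the scales}
Now fix $\ve=\min\{\ve_0/4,\ve_1/2\}$, and suppose that the series diverges. Let $\eta_m^*$ solve $\Gamma(2^m,\eta_m^*)=1$, and put
\begin{gather*}
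\eta_m=\min\{\psi(2^{m+1}),\eta_m^*\},\qquad r_m=\eta_m/2^m,\\
\Gamma_m=\Gamma(2^m,\eta_m),\qquad A_m=A_{2^m}(\eta_m).
\end{gather*}
Then $\limsup_mA_m\subset K\cap W_d(\psi,\theta)$ and $\Gamma_m\le1$. The series in \eqref{e:dyadic} diverges, so $\sum_m\Gamma_m=\infty$. By \eqref{e:negl}, this remains true for the sum over those $m$ for which $(2^m,\eta_m)$ is admissible.

We also have
\begin{equation}\label{e:lac}
r_{m+1}\le r_m/2.
\end{equation}
Indeed, the sequence $\psi(2^{m+1})/2^m$ has this property. So does $\eta_m^*/2^m$, because along it $r^d\chi(r)$ is divided by $2^n$ at each step, whereas halving $r$ divides $r^d\chi(r)$ by at most $2^d$.

\begin{lemma}\label{l:family}
Let $\omega$ be a word, let $m_0\in\N$, and let $Z\ge1$ satisfy $Z\le\chi(r_m)$ for all large $m$. There is a finite set $\cC$ of proper extensions of $\omega$, none a prefix of another, such that each $K_\sigma$, $\sigma\in\cC$, lies in some $A_m$ with $m\ge m_0$, and
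\[
\sum_{\sigma\in\cC}f(\rho_\sigma)\gg Zp_\omega,\qquad\sum_{\sigma\in\cC,\,\sigma\succeq\upsilon}f(\rho_\sigma)\ll Zp_\upsilon+f(\rho_\upsilon)\quad\text{for all }\upsilon.
\]
The implied constants do not depend on $\omega$, $m_0$ or $Z$.
\end{lemma}
\begin{proof}
Choose a finite set $I$ of admissible indices $m\ge m_0$ with $Z\le\sum_{m\in I}\Gamma_m\le2Z$. Take them so large that $Z\le\chi(r_m)$ and Proposition \ref{p:good} provides a family $\cG_m$. Put
\[
\Theta(\upsilon)=\sum_{m\in I}\ \sum_{\sigma\in\cG_m,\,\sigma\succeq\upsilon}f(\rho_\sigma).
\]
On $\cG_m$ we have $f(\rho_\sigma)\asymp p_\sigma\chi(r_m)$. So $\Theta(\omega)\gg Zp_\omega$ by Proposition \ref{p:good}(2).

Only indices with $r_m\le C\rho_\upsilon$ contribute to $\Theta(\upsilon)$, and for them $\chi(r_m)\ll(\rho_\upsilon/r_m)^\ve\chi(\rho_\upsilon)$. By Proposition \ref{p:good}(3) and \eqref{e:lac},
\begin{equation}\label{e:pack}
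\Theta(\upsilon)\ll p_\upsilon\sum_{m\in I}\Gamma_m+f(\rho_\upsilon)\sum_{r_m\le C\rho_\upsilon}(r_m/\rho_\upsilon)^{\ve_1/2}\ll Zp_\upsilon+f(\rho_\upsilon).
\end{equation}

Let $\cC$ consist of the words of $\bigcup_{m\in I}\cG_m$ that have no proper prefix in this union. The upper bound follows from \eqref{e:pack}. For $\sigma\in\cC$ we have $Z\le\chi(\rho_\sigma)$, so \eqref{e:pack} also gives $\Theta(\sigma)\ll f(\rho_\sigma)$. Hence
\[
Zp_\omega\ll\Theta(\omega)=\sum_{\sigma\in\cC}\Theta(\sigma)\ll\sum_{\sigma\in\cC}f(\rho_\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Completing the proof of Theorem \ref{t:main}]
Write $W=K\cap W_d(\psi,\theta)$.

Suppose first that $\chi$ is bounded. Then $\cH^f|_K$ is a constant multiple of $\mu$. Lemma \ref{l:family} with $Z=1$ gives $\mu_\omega(\bigcup_{m\ge m_0}A_m)\ge c_f>0$ for all $\omega$ and $m_0$. So $\mu_\omega(W)\ge c_f$ for all $\omega$. These numbers are the conditional probabilities of the preimage of $W$ on the cylinders of $\Lambda^\N$, for the Bernoulli measure with weights $p_i$. Martingale convergence gives $\mu(W)=1$.

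Suppose now that $\chi(r)\to\infty$ as $r\to0$. We use a Cantor construction like that of the mass transference principle \cite{BV}. Apply Lemma \ref{l:family} with $Z=C\chi(\rho_\omega)$, where $C$ is a large constant, and with $m_0$ larger than the length of $\omega$. Since $\chi(\rho_\omega)\le\chi(\rho_\upsilon)$ for $\upsilon\succeq\omega$, we get families $\cC(\omega)$ with
\begin{equation}\label{e:children}
\sum_{\sigma\in\cC(\omega)}f(\rho_\sigma)\ge f(\rho_\omega),\qquad\sum_{\sigma\in\cC(\omega),\,\sigma\succeq\upsilon}f(\rho_\sigma)\ll f(\rho_\upsilon)\quad(\upsilon\succeq\omega).
\end{equation}

Fix $0<\rho<1$. Take $\Sigma(\rho)$ as the first generation, and let $\cC(\omega)$ be the set of children of $\omega$. Give each $\omega\in\Sigma(\rho)$ the mass $f(\rho_\omega)$. Divide the mass of every word among its children $\sigma$ in proportion to $f(\rho_\sigma)$. This defines a measure $\nu$ on $\Lambda^\N$ of total mass at least $\chi(\rho)$, whose image in $K$ is carried by $W$.

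By the first inequality in \eqref{e:children}, the cylinder $[\sigma]$ of a word of any generation satisfies $\nu[\sigma]\le f(\rho_\sigma)$. Let $\upsilon$ be any word with $\rho_\upsilon\le\rho$. Applying the second inequality to its longest prefix $\omega$ that belongs to a generation, we get $\nu[\upsilon]\ll f(\rho_\upsilon)$. By bounded overlap, the image of $\nu$ gives mass $\ll f(|U|)$ to every set $U$ with $0<|U|\le\rho$. The mass distribution principle yields $\cH^f(W)\gg\chi(\rho)$, with a constant independent of $\rho$. Letting $\rho\to0$ gives $\cH^f(W)=\infty=\cH^f(K)$.
\end{proof}

\section{Proof of Corollary \ref{c:main}}
(1) Put $\tau=\tau(\psi)$ and take $f(r)=r^s$ with $\delta-\ve\le s\le\delta$. The series is $\sum_qq^d(\psi(q)/q)^{d-\delta+s}$, and $s(\tau)$ is the solution of $(1+\tau)(d-\delta+s)=d+1$. So the series converges if $s>s(\tau)$. There are arbitrarily large $Q$ with $\psi(Q)\ge Q^{-\tau-o(1)}$. If $s<s(\tau)$, the sum over $Q/2<q\le Q$ tends to infinity along these $Q$, by monotonicity. Theorem \ref{t:main} gives the formula.

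(2) For $\psi_\tau$ and $s=s(\tau)$ the series is harmonic. Thus $K\cap W_d(\psi_\tau,\theta)$ has infinite $\cH^{s(\tau)}$-measure. Each set $K\cap W_d(\psi_{\tau+1/j},\theta)$, $j\ge1$, is $\cH^{s(\tau)}$-null. Removing these sets leaves a subset of $E_d(\tau,\theta)$.

(3) Under the open set condition, let $\tau\downarrow1/d$ in (1). In general, choose $d+1$ affinely independent points of $K$. For small $\rho$, they lie in pairwise disjoint sets $K_\sigma$ with $\sigma\in\Sigma(\rho)$. Extend these words to a maximal family $\Sigma'\subset\Sigma(\rho)$ with pairwise disjoint $K_\sigma$. By maximality, $K$ is covered by $\#\Sigma'$ balls of radius $2\rho|K|$, so $\#\Sigma'\ge\rho^{-\hdim K+o(1)}$ as $\rho\to0$.

The attractor $K'\subset K$ of $\{\phi_\sigma:\sigma\in\Sigma'\}$ is strongly separated, and therefore has dimension at least $\hdim K-o(1)$. It has a point near each of the chosen points, so it lies in no hyperplane. Apply the first case to $K'$ and let $\rho\to0$.\qed

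\section{Proof of Theorem \ref{t:sharp}}
By \eqref{e:cusp}, we can fix $H_1$ such that $\mu\{x:\hgt(a(t)u(x)\Z^n)>H_1\}\le2^{-d-1}$ for all large $t$. We construct Lipschitz maps $\theta_j$ and times $t_j$, starting from $\theta_0=0$ and $t_0=1$. Implied constants will not depend on $j$.

Let $t=t_j\ge2t_{j-1}$ be large, so that in particular $\theta_{j-1}$ has Lipschitz constant at most $t^{d/n}$. Tile $\R^d$ by cubes $B$ of side $1/t$. By averaging over translates of the tiling, we may assume that the concentric cubes $\frac12B$ have total $\mu$-measure at least $2^{-d}$. Keep those $B$ which contain a point $x_B\in K$ with $\hgt(a(t)u(x_B)\Z^n)\le H_1$. The union $U_j$ of the corresponding cubes $\frac12B$ satisfies $\mu(U_j)\ge2^{-d-1}$.

For each such $B$, the set $a(t)u(x_B)(\Z^n-(\theta_{j-1}(x_B),0))$ has bounded covering radius. It therefore contains a point $v$ with $v_n\ge1$ and $|v|\ll1$. This gives $(\bp_B,q_B)\in\Z^n$ with $t^{d/n}\le q_B\ll t^{d/n}$ such that
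\[
e_B(x):=q_Bx+\bp_B-\theta_{j-1}(x)
\]
is $O(t^{-1/n})$ at $x_B$. The Lipschitz constant of $e_B$ is $O(t^{d/n})$, so $e_B=O(t^{-1/n})$ on all of $B$. Take $O(t)$-Lipschitz functions $\varphi_B:\R^d\to[0,1]$ which equal $1$ on $\frac12B$ and vanish outside $B$. Set
\[
\theta_j=\theta_{j-1}+\sum_B\varphi_Be_B.
\]
Then $\theta_j(x)=q_Bx+\bp_B$ on $\frac12B$. The difference $\theta_j-\theta_{j-1}$ has supremum $O(t_j^{-1/n})$ and Lipschitz constant $O(t_j^{d/n})$. We take $t_j$ so large that this supremum is at most $2^{-j}\psi(q)$ for each of the finitely many denominators $q$ used at earlier stages.

Let $\theta=\lim_j\theta_j$. Since $t_j\ge2t_{j-1}$,
\[
|\theta(x)-\theta(x')|\ll\sum_j\min\big\{t_j^{-1/n},\ t_j^{d/n}|x-x'|\big\}\ll|x-x'|^{1/n}.
\]
If $x$ lies in a cube $\frac12B$ of stage $j$, then $\|q_Bx-\theta(x)\|\le\sum_{i>j}2^{-i}\psi(q_B)<\psi(q_B)$, and $q_B\ge t_j^{d/n}$. Therefore $W_d(\psi,\theta)$ contains $\limsup_jU_j$, which has $\mu$-measure at least $2^{-d-1}$.\qed

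\end{document}
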